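\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,esint}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\def\K{K\"ahler }
\def\KR{K\"ahler-Ricci }
\def\Ric{\mathrm{Ric}}
\def\Rm{\mathrm{Rm}}
\def\OB{\mathrm{OB}}
\def\inj{\mathrm{inj}}
\def\Vol{\mathrm{Vol}}
\def\p{\partial}
\def\ddb{\sqrt{-1}\partial\bar\partial}
\def\heat{(\partial_t-\Delta)}
\def\e{\varepsilon}
\def\C{\mathbb{C}}
\def\B{\mathbb{B}}
\def\CP{\mathbb{CP}}
\def\tR{\mathcal{R}}
\def\HH{\mathbf{H}}

\begin{document}

\title[Orthogonal bisectional curvature bounded from below]{K\"ahler manifolds with orthogonal bisectional curvature bounded from below}
\author{Claude}
\date{Autonomous unpublished manuscript}

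\begin{abstract}
Lee and Tam showed that non-collapsed limits of \K manifolds with lower bounds on both the orthogonal bisectional curvature and the Ricci curvature are complex manifolds. We remove the Ricci bound, for manifolds that satisfy a Sobolev inequality and contain no rational curves of small area. These two conditions follow from the hypotheses of Lee and Tam, and neither can be omitted. They are necessary and sufficient for uniform smoothing by the \KR flow. We also prove that a complete \K manifold with non-negative orthogonal bisectional curvature, non-negative Ricci curvature and maximal volume growth is biholomorphic to $\C^n$.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns complete \K manifolds of complex dimension $n\ge2$ on which only the \emph{orthogonal bisectional curvature} is bounded from below. We write $\OB\ge k$ if
$$R(X,\bar X,Y,\bar Y)\ge k|X|^2|Y|^2$$
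for all orthogonal $X,Y\in T^{1,0}M$. This bounds the scalar curvature $\tR$ from below, but not the Ricci curvature.

Lee and Tam \cite[Theorem 1.1]{LT} considered complete non-compact \K manifolds $(M_i,g_i,p_i)$ with
\begin{equation}\label{e-LT}
\OB(g_i)\ge-1,\qquad \Ric(g_i)\ge-1,\qquad \Vol\, B_{g_i}(p_i,1)\ge v>0.
\end{equation}
They proved that a subsequence converges in the pointed Gromov-Hausdorff sense to a space homeomorphic to a complex manifold. The Ricci bound supplies precompactness, volume comparison and the control of distances along the \KR flow. It cannot simply be deleted: Appendix \ref{s-examples} gives a non-collapsed sequence with $\OB\ge0$ whose limit has odd dimension. The manifolds in that example contain rational curves whose areas tend to zero. We show that this is the only obstruction, provided non-collapsing is expressed by a Sobolev inequality.

\begin{defn}\label{d-H}
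Let $\Lambda\ge1$ and $r>0$. A \K metric satisfies $\HH(\Lambda,r)$ on an open set $U$ if
\begin{enumerate}
\item[(H1)] $\OB\ge-\Lambda r^{-2}$ on $U$;
\item[(H2)] for all $f\in C_c^\infty(U)$,
$$\Big(\int|f|^{\frac{2n}{n-1}}dV\Big)^{\frac{n-1}{n}}\le\Lambda\int\big(|\nabla f|^2+(\tR_++r^{-2})f^2\big)dV;$$
\item[(H3)] every non-constant holomorphic map $\CP^1\to U$ has area at least $r^2/\Lambda$.
\end{enumerate}
We write $\HH(\Lambda)$ for $\HH(\Lambda,1)$.
\end{defn}

The condition is invariant under scaling, and it persists when $r$ or $U$ is made smaller. The ordinary Sobolev inequality implies (H2). Condition (H3) holds automatically with $r=1$ on Stein manifolds and on manifolds with integral \K class.

Our \KR flows will satisfy the following estimates:
\begin{equation}\label{e-est}
\left\{
\begin{array}{ll}
|\Rm(g(t))|\le at^{-1}, & \inj_{g(t)}\ge\sqrt{a^{-1}t},\\[2pt]
\OB(g(t))\ge-L, & g(t)\le Lg(s)\ \text{ for } s\le t.
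\end{array}\right.
\end{equation}
The last one takes the place of a Ricci lower bound.

\begin{thm}\label{t-GH}
Let $(M_i^n,g_i,p_i)$, $n\ge2$, be pointed complete \K manifolds, compact or not.
\begin{enumerate}
\item[{\bf(I)}] Suppose that for each $k\in\mathbb N$ there is $\Lambda_k$ such that every $g_i$ satisfies $\HH(\Lambda_k)$ on $B_{g_i}(p_i,k)$. Then a subsequence converges in the pointed Gromov-Hausdorff sense to a complete length space $(M_\infty,d_\infty,p_\infty)$. The space $M_\infty$, with the topology of $d_\infty$, is a complex manifold of dimension $n$. In holomorphic coordinates, $d_\infty$ is locally bi-H\"older equivalent to the Euclidean distance.

Moreover, there are constants $a_k,L_k,T_k>0$ and a \KR flow $g_\infty(t)$ that is defined on each set $B_{d_\infty}(p_\infty,k)\times(0,T_k]$ and satisfies \eqref{e-est} there with $a=a_k$, $L=L_k$.

\item[{\bf(II)}] If $\Lambda_k$ is independent of $k$, then $g_\infty(t)$ can be taken to be a complete flow on $M_\infty\times(0,T]$ satisfying \eqref{e-est} and
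$$L^{-1}d_{g_\infty(t)}\le d_\infty\le d_{g_\infty(t)}+L\sqrt t .$$
\end{enumerate}
\end{thm}

The assumptions \eqref{e-LT} imply those of Theorem \ref{t-GH}; see Remark \ref{r-LT}. The converse fails, since our hypotheses allow $\inf\Ric(g_i)\to-\infty$ on balls of fixed radius; see Appendix \ref{s-examples}. That appendix shows that (H3) is needed, and collapsing flat tori show that (H2) is needed. For $n=1$ the condition on $\OB$ is empty.

Before \cite{LT}, Liu \cite{Liu1} had shown that non-collapsed limits with a lower bound on the full bisectional curvature are normal analytic spaces. Lott \cite{Lott} later studied their metric geometry. The method of \cite{LT} comes from work on the Ricci flow by Bamler, Cabezas-Rivas and Wilking \cite{BCRW}, Hochard \cite{Ho1,Ho2}, Simon and Topping \cite{ST2}, and McLeod and Topping \cite{MT}. Lee \cite{Lee} replaced pointwise lower bounds by strong Kato bounds on compact manifolds, including a \K version for the bisectional curvature. In these results the negative part of the Ricci curvature is controlled by assumption, either pointwise or in an integral sense.

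Theorem \ref{t-GH} rests on an existence theorem for the flow, whose hypotheses turn out to be exactly the right ones.

\begin{thm}\label{t-flow}
Let $(M^n,g_0)$, $n\ge2$, be a complete \K manifold with $\OB(g_0)\ge-\Lambda$.
\begin{enumerate}
\item[{\bf(I)}] If $g_0$ satisfies $\HH(\Lambda)$ on $M$, then there is a complete \KR flow on $M\times[0,T]$ starting from $g_0$ and satisfying \eqref{e-est}. The constants $a,L,T$ depend only on $n$ and $\Lambda$.
\item[{\bf(II)}] Conversely, suppose that a complete \KR flow on $M\times[0,T]$ starts from $g_0$ and satisfies the first line of \eqref{e-est}. Then $g_0$ satisfies $\HH(\Lambda')$ on $M$ for some $\Lambda'=\Lambda'(n,\Lambda,a,T)$, even with the term $\tR_+$ omitted from {\rm(H2)}. Moreover,
$$r^{2n}/\Lambda'\le\Vol\,B_{g_0}(x,r)\le\Lambda' r^{2n}\qquad\text{for all }x\in M,\ r\le1/\Lambda'.$$
\end{enumerate}
\end{thm}

Applying part {\bf(I)} at all scales gives a uniformization theorem.

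\begin{cor}\label{c-unif}
Let $(M^n,g_0)$, $n\ge2$, be a complete \K manifold with $\OB\ge0$ and without rational curves. Suppose that for some $\Lambda$ and all $f\in C_c^\infty(M)$,
\begin{equation}\label{e-Sob}
\Big(\int|f|^{\frac{2n}{n-1}}dV\Big)^{\frac{n-1}{n}}\le\Lambda\int\big(|\nabla f|^2+\tR f^2\big)dV.
\end{equation}
Then $M$ is biholomorphic to $\C^n$. In particular, this holds for every complete non-compact \K manifold with $\OB\ge0$, $\Ric\ge0$ and maximal volume growth.
\end{cor}

In the last situation, Lee and Tam \cite[Corollary 1.1]{LT} identified $M$ with a pseudoconvex domain in $\C^n$ and asked whether it is $\C^n$ itself. For non-negative bisectional curvature and maximal volume growth this is a theorem of Liu \cite{Liu2}, following Chau and Tam \cite{CT1}. A recent preprint \cite{OA} announces Yau's conjecture for positive bisectional curvature with no volume assumption. The metrics in Corollary \ref{c-unif} can have negative bisectional curvature, and even negative Ricci curvature, at some points. The last step of our proof uses the solution of Bedford's conjecture by Bera and Verma \cite{BV}.

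The main new tool is a Schwarz lemma. If $\OB\ge0$ and $f$ is holomorphic, then $\log|df|^2$ is plurisubharmonic along the level sets of $f$. Averaging over complex hyperplanes turns an integral bound for a metric into a pointwise lower bound, and this gives $g(t)\le Lg(s)$. The Chern-Levine-Nirenberg inequality replaces volume comparison. Finally, Y. Li's classification of ancient solutions \cite{Li} shows that any failure of the curvature estimate produces a small rational curve.

Two points are left open. We do not know whether, given (H1) and (H3), condition (H2) can be weakened to a lower bound on volumes of balls. We also do not prove that $d_{g_\infty(t)}\to d_\infty$ as $t\to0$, which is shown in \cite{LT} under \eqref{e-LT}.

Section \ref{s-est} contains the a priori estimates. In Section \ref{s-exist} we construct the flows and prove Theorem \ref{t-flow}. Theorem \ref{t-GH} and Corollary \ref{c-unif} are proved in Section \ref{s-app}. Appendix \ref{s-aux} states the main results that we quote, and Appendix \ref{s-examples} gives the examples.

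\section{Curvature estimates}\label{s-est}

Throughout, $n\ge2$. A \emph{flow} is a smooth solution of $\p_t\omega=-\Ric(\omega)$ on $W\times[0,T]$ with initial metric $g_0$, where $W$ is an open subset of a complete \K manifold $(M,g_0)$. We put $\Delta=g^{i\bar j}\p_i\p_{\bar j}$ and $\tR=g^{i\bar j}R_{i\bar j}$, so that $\p_tdV_t=-\tR\,dV_t$. Balls, distances and volumes for $g(t)$ are written $B_t$, $d_t$ and $\Vol_t$. Euclidean balls in $\C^n$ are written $\B(z,s)$, with $\B(s)=\B(0,s)$ and $\B=\B(1)$. The Euclidean metric is $g_E$. Constants $C_n$ depend only on $n$ and may change from line to line.

\begin{defn}
Let $a\ge4$. A flow is \emph{$a$-controlled} on an open set $U\subset W$ if $|\Rm|\le a/t$ on $U\times(0,T]$, and $\inj_{g(t)}(x)\ge s$ whenever $s\le\sqrt{t/a}$ and $B_t(x,s)\Subset U$.
\end{defn}

Let $\ell$ and $u$ be the least non-negative functions with $\OB\ge-\ell$ and $\Ric\ge-ug$. Fix $c_n$ such that $\ell\le c_n|\Rm|$. For orthonormal $e_1,e_2$, average the bound on $\OB$ over the pairs $e_1\pm e^{\sqrt{-1}\theta}e_2$. This gives $R_{1\bar11\bar1}+R_{2\bar22\bar2}\ge-4\ell$, and therefore
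\begin{equation}\label{e-alg}
R_{1\bar1}+R_{2\bar2}\ge-C_n\ell,\qquad \tR\ge-C_n\ell,\qquad u\le\tR+C_n\ell\ \text{ if }n\ge3.
\end{equation}

\subsection{A Schwarz lemma}

\begin{lma}\label{l-Schwarz}
Let $g$ be a \K metric near $\overline{\B(z_0,s)}$ with $\omega=\ddb\varphi$ and $\OB\ge-K$, where $K\ge0$. Put $P=\mathrm{tr}_g\,g_E$. Then
$$\log P(z_0)\le\fint_{\B(z_0,s)}\log P+K\mathop{\rm osc}_{\B(z_0,s)}\varphi+C_n,$$
where the average is taken with respect to Lebesgue measure.
\end{lma}

\begin{proof}
Let $\xi$ be a constant $(1,0)$-form of Euclidean length one, and let $X$ be its $g$-dual vector. Since $\xi$ is holomorphic, for any $Y\in T^{1,0}$ we have
\begin{align*}
(\p\bar\p\log|\xi|_g^2)(Y,\bar Y)&=\frac{|\nabla_Y\xi|^2|\xi|^2-|\langle\nabla_Y\xi,\xi\rangle|^2}{|\xi|^4}+\frac{R(X,\bar X,Y,\bar Y)}{|X|^2}\\
&\ge\frac{R(X,\bar X,Y,\bar Y)}{|X|^2}.
\end{align*}
If $\xi(Y)=0$, then $Y$ is $g$-orthogonal to $X$, and the right side is at least $-K|Y|_g^2$. So $\log|\xi|_g^2+K\varphi$ is subharmonic on every affine complex line parallel to $\ker\xi$. As $|\xi|_g^2\le P$, for each Euclidean unit vector $Y\in\ker\xi$ and each $s'<s$ we obtain
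$$\log|\xi|_g^2(z_0)\le\frac1{2\pi}\int_0^{2\pi}\log P(z_0+s'e^{\sqrt{-1}\theta}Y)\,d\theta+K\,\mathrm{osc}\,\varphi.$$
Average over the pairs $(\xi,Y)$ with the $U(n)$-invariant probability measure. Such pairs exist because $n\ge2$, and $Y$ is uniformly distributed on the unit sphere. Averaging also in $s'$ turns the first term on the right into $\fint\log P$. After a unitary change of coordinates, $|\xi|_g^2(z_0)\ge n^{-1}P(z_0)|\xi_1|^2$. Since $\log|\xi_1|$ is integrable on the sphere, the average of the left side is at least $\log P(z_0)-C_n$.
\end{proof}

\begin{lma}\label{l-chart}
Let $g(t)$, $t\in[0,1]$, be $a$-controlled on $B_1(y,1)\Subset W$. There are $r_0=r_0(n,a)\in(0,\frac18)$ and a holomorphic embedding $\Phi:\B(4r_0)\to B_1(y,1)$ with $\Phi(0)=y$ that has the following properties. Put $\Omega=\Phi(\B(2r_0))$.
\begin{enumerate}
\item[(a)] In this chart $\frac12g_E\le g(1)\le2g_E$, so $B_1(y,r_0)\subset\Omega$. The derivatives of $g(1)$ are bounded in terms of $n$, $a$ and their order.
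\item[(b)] $\Vol_t(\Omega)\le C(n,a)$ for all $t\in[0,1]$.
\end{enumerate}
If also $\ell\le K$ on $B_1(y,1)\times[0,1]$, then for some $C=C(n,a,K)$:
\begin{enumerate}
\item[(c)] $g(1)\le Cg(t)$ on $\Omega$ for all $t\in[0,1]$;
\item[(d)] $\int_0^\sigma\int_\Omega|\tR|\,dV_t\,dt\le C\sigma\log(2/\sigma)$ for all $\sigma\in(0,1]$.
\end{enumerate}
\end{lma}

\begin{proof}
By Shi's estimates \cite{Shi}, $g(1)$ has bounded geometry of all orders near $y$. So a chart with (a) exists by \cite[Proposition 1.2]{TY}. Decreasing $r_0$, we can write $\omega(1)=\ddb\varphi_1$ on $\B(4r_0)$ with $|\varphi_1|\le C$.

The curvature bound gives
\begin{equation}\label{e-power}
t^{\nu}g(1)\le g(t)\le t^{-\nu}g(1),\qquad \nu=C_na.
\end{equation}
Put $\varphi_t=\varphi_1-\int_t^1\log\det g(\tau)\,d\tau$. Then $\omega(t)=\ddb\varphi_t$ for $t\in[0,1]$, and \eqref{e-power} gives
\begin{equation}\label{e-pot}
|\varphi_t|\le C,\qquad|\varphi_\sigma-\varphi_0|\le C\sigma\log(2/\sigma).
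\end{equation}
By the Chern-Levine-Nirenberg inequality \cite[III.3.3]{De},
\begin{equation}\label{e-CLN}
\int_{\B(3r_0)}\omega_E^j\wedge\omega(s)^k\wedge\omega(t)^{n-j-k}\le C
\end{equation}
for all $s,t\in[0,1]$ and all $j,k\ge0$ with $j+k\le n$. This contains (b).

Now assume $\ell\le K$. Then $\tR\ge-C_nK$, so $\omega(t)^n\ge C^{-1}\omega_E^n$. With $P=\mathrm{tr}_{g(t)}g_E$,
$$\int_{\B(3r_0)}P\,\omega_E^n\le C\int_{\B(3r_0)}\omega_E\wedge\omega(t)^{n-1}\le C.$$
Apply Jensen's inequality and Lemma \ref{l-Schwarz} on the balls $\B(z_0,r_0)$ with $z_0\in\B(2r_0)$. We get $P\le C$ on $\Omega$, which is (c).

For (d), fix a cutoff function $\chi$ supported in $\B(3r_0)$ and equal to $1$ on $\B(2r_0)$. Integration by parts gives
\begin{align*}
n!\int_0^\sigma\!\!\int\chi\tR\,dV_t\,dt&=\int\chi\,\big(\omega(0)^n-\omega(\sigma)^n\big)\\
&=\sum_{k=0}^{n-1}\int(\varphi_0-\varphi_\sigma)\,\ddb\chi\wedge\omega(0)^k\wedge\omega(\sigma)^{n-1-k}.
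\end{align*}
By \eqref{e-pot} and \eqref{e-CLN}, this is at most $C\sigma\log(2/\sigma)$. Since $|\tR|\le\tR+C_nK$, (d) follows.
\end{proof}

The same charts control the initial distance. Let $\beta$ be the constant of the shrinking balls Lemma \ref{l-balls}.

\begin{lma}\label{l-Holder}
Put $D_0=4+2\beta\sqrt a$. Let $g(t)$, $t\in[0,1]$, be $a$-controlled with $\ell\le K$ on $B_0(y,D_0)\Subset W$. Define $\Psi(z)=\Phi(r_0z)$ on $\B$. There are $C$ and $\theta\in(0,1)$, depending only on $n,a,K$, such that for all $z,w\in\B$,
\begin{equation}\label{e-Holder}
\begin{gathered}
C^{-1}|z-w|\le d_0(\Psi(z),\Psi(w))\le C|z-w|^\theta,\\
B_0\big(\Psi(z),C^{-1}(1-|z|)\big)\subset\Psi(\B).
\end{gathered}
\end{equation}
\end{lma}

\begin{proof}
We have $B_1(y,1)\subset B_0(y,1+\beta\sqrt a)$, so Lemma \ref{l-chart} applies and $g_0\ge C^{-1}g_E$ on $\Omega$. A curve starting in $\Psi(\B)$ either stays in $\Omega$ or crosses the annulus $\Phi(\B(2r_0)\setminus\B(r_0))$. This gives the lower bound. The inclusion follows in the same way, by considering a curve from $\Psi(z)$ until it first leaves $\Psi(\B)$.

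For the upper bound let $h=|z-w|/2\in(0,1)$ and $t=h^{2/(\nu+1)}$. By \eqref{e-power}, the image of the segment from $z$ to $w$ has $g(t)$-length at most $t^{-\nu/2}h=\sqrt t$. Lemma \ref{l-balls} gives $d_0(\Psi(z),\Psi(w))\le(2+\beta\sqrt a)\sqrt t$. So we can take $\theta=1/(\nu+1)$.
\end{proof}

\subsection{Persistence of the lower bound on $\OB$}

Put $\hat u=u$ if $n=3$, and $\hat u=0$ otherwise. For $n\ne3$ the next inequality is due to Li and Ni \cite{LN}. We give the computation to show the additional term in dimension three.

\begin{lma}\label{l-evol}
In the barrier sense, and hence in the sense of distributions,
$$\heat\ell\le(\tR+\hat u)\ell+C_n\ell^2.$$
\end{lma}

\begin{proof}
It suffices to consider a point where $\ell>0$. In an evolving unitary frame, $\heat\Rm=Q(\Rm)$, where
$$Q(S)_{1\bar12\bar2}=\sum_{p,q}\big(S_{1\bar1p\bar q}S_{q\bar p2\bar2}+|S_{1\bar2p\bar q}|^2-|S_{1\bar p2\bar q}|^2\big).$$
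Let $I_{i\bar jk\bar l}=\delta_{ij}\delta_{kl}+\delta_{il}\delta_{kj}$ and $S=\Rm+\ell I$. Then $S$ has $\OB\ge0$, and we may choose the frame so that $S_{1\bar12\bar2}=0$. At such a pair $Q(S)_{1\bar12\bar2}\ge0$. This is the invariance of $\OB\ge0$, due to Cao and Hamilton; see \cite{GZ,Wi}. Expanding gives
$$Q(\Rm)_{1\bar12\bar2}\ge Q(S)_{1\bar12\bar2}-\ell(R_{1\bar1}+R_{2\bar2})-C_n\ell^2.$$
Extend the frame by radial parallel transport. Then $-R_{1\bar12\bar2}$ is a lower barrier for $\ell$, and so $\heat\ell\le(R_{1\bar1}+R_{2\bar2})\ell+C_n\ell^2$.

Finally, $R_{1\bar1}+R_{2\bar2}=\tR-\sum_{j\ge3}R_{j\bar j}$. The sum is empty if $n=2$ and is at least $-u$ if $n=3$. If $n\ge4$, it is at least $-C_n\ell$ by \eqref{e-alg}.
\end{proof}

To handle $\hat u$ we need a bound strictly better than $u\le1/t$.

\begin{lma}\label{l-u}
Let $n\ge3$. There is $\delta=\delta(n,a)\in(0,1)$ with the following property. If $g(t)$, $t\in[0,1]$, is $a$-controlled with $\ell\le\delta$ on $B_1(y,\delta^{-1})\Subset W$, then $u(y,1)\le1-\delta$.
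\end{lma}

\begin{proof}
Otherwise take counterexamples with $\delta\to0$. Hamilton's compactness theorem \cite{Ha} gives a complete limit flow on $(0,1]$ with $|\Rm|\le a/t$, $\OB\ge0$ and $u(y,1)\ge1$. By Lemma \ref{l-chart}(b), $\Vol_t(B_1(y,r_0))$ is bounded as $t\to0$.

When $\OB\ge0$ we have $\heat u\le-u^2$ in the barrier sense \cite[Lemma 5.1]{LN}. The maximum principle on $[\e,1]$, with $\e\to0$, gives $u\le1/t$. The function $w=1/t-u\ge0$ satisfies $\heat w\ge-(1/t+u)w$ and vanishes at $(y,1)$. By the strong maximum principle, $u\equiv1/t$. Then $\tR\ge1/t$ by \eqref{e-alg}, so $dV_t\ge t^{-1}dV_1$. This contradicts the volume bound.
\end{proof}

\begin{lma}\label{l-step}
There are $\e,D>0$, depending only on $n$ and $a$, with the following property. Let $g(t)$, $t\in[0,1]$, be $a$-controlled on $B_1(x,D)\Subset W$, and let $0<K\le c_na$. If $\ell\le4K$ on $B_1(x,D)\times[0,1]$ and $\ell(\cdot,0)\le\e K$ on $B_1(x,D)$, then $\ell(x,1)<K$.
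\end{lma}

\begin{proof}
Here $C$ depends only on $n$ and $a$, and $D$ is large. Lemma \ref{l-chart} applies at each point of $B_1(x,D-1)$, so $g(1)\le Cg(t)$ on that ball.

We first claim that on $B_1(x,\frac D2+2)\times(0,1]$,
\begin{equation}\label{e-uhat}
\hat u\le|\tR|+C,\qquad \hat u\le(1-\delta)t^{-1}+C.
\end{equation}
Only $n=3$ needs proof; in other dimensions take $\delta=\frac12$. The first bound is \eqref{e-alg}. For the second, let $t\le\delta/(4c_na)$, so that $t\ell\le\delta$. For $y$ in the ball considered, $B_t(y,\sqrt t/\delta)\subset B_1(y,C/\delta)\Subset B_1(x,D-1)$. So Lemma \ref{l-u} applies after rescaling time $t$ to $1$. For larger $t$ use $|\Rm|\le a/t$.

Next we choose a weight. By volume comparison for $g(1)$, the ball $B_1(x,s)$, $s\le D-2$, is covered by at most $Ce^{A_0s}$ balls of radius $r_0$ centred in it, where $A_0=A_0(n,a)$. Mollifying $d_1(x,\cdot)$ gives a smooth function $\eta$ on $B_1(x,D-1)$ with $|\eta-d_1(x,\cdot)|\le1$ and $|\nabla\eta|+|\nabla^2\eta|\le C$ with respect to $g(1)$. Let $\chi$ be a fixed cutoff function equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Put
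$$\zeta=e^{-(A_0+2)\eta}\,\chi(\eta-D/2).$$
The form $\ddb\zeta$ does not depend on $t$, and $g(1)\le Cg(t)$. Hence on the support of $\zeta$, for all $t\in[0,1]$,
$$|\Delta_{g(t)}\zeta|\le C\zeta+Ce^{-(A_0+2)D/2}.$$
Summing Lemma \ref{l-chart}(b) and (d) over the coverings, we obtain
\begin{gather*}
\int\zeta\,dV_t\le C,\qquad e^{-(A_0+2)D/2}\,\Vol_t(\mathrm{supp}\,\zeta)\le Ce^{-D},\\
\int_0^\sigma\!\!\int\zeta|\tR|\,dV_t\,dt\le C\sigma\log(2/\sigma).
\end{gather*}

Let $\psi=\ell/K\in[0,4]$ and $m(t)=\int\psi\zeta\,dV_t$. By Lemma \ref{l-evol}, $\heat\psi\le(\tR+\hat u+C)\psi$. The term $\tR\psi$ cancels against the derivative of $dV_t$, so for almost every $t$,
\begin{equation}\label{e-m}
m'\le\int\hat u\,\psi\zeta\,dV_t+Cm+Ce^{-D}.
\end{equation}
Let $\sigma\in(0,\frac12)$. We have $m(0)\le C\e$. Integrating \eqref{e-m} over $[0,\sigma]$ with the first bound in \eqref{e-uhat} gives
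$$m(\sigma)\le C\e+C\sigma\log(2/\sigma).$$
On $[\sigma,1]$ we use the second bound and Gronwall's inequality. This gives
$$m(t)\le C\sigma^{\delta-1}(\e+e^{-D})+C\sigma^\delta\log(2/\sigma)\qquad\text{for }t\in[\sigma,1].$$
On $B_1(x,r_0)\times[\frac12,1]$ the geometry and the potential $\tR+\hat u$ are bounded. The parabolic mean value inequality therefore gives $\psi(x,1)\le C\sup_{[1/2,1]}m$. Choose first $\sigma$, and then $\e$ and $D$, to make this less than $1$.
\end{proof}

The point selection in the next proof is that of Hochard \cite{Ho2}; see also \cite[Theorem 1.2]{LT2}. Those versions assume a Ricci lower bound or a volume upper bound for $g_0$.

\begin{prop}\label{p-OB}
There is $C_1=C_1(n,a)$ with the following property. If $g(t)$, $t\in[0,T]$, is $a$-controlled on $B_0(p,s)\Subset W$ and $\OB(g_0)\ge-s^{-2}$ there, then
$$\OB(g(t))\ge-C_1s^{-2}\quad\text{on }B_0(p,s/2)\times[0,T].$$
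\end{prop}

\begin{proof}
Assume $s=1$, and put $\rho=1-d_0(p,\cdot)$ on $B_0(p,1)$. Suppose that $\rho^2\ell$ reaches a value $A>1$ for the first time at $(x,t_0)$. Put $K_0=\ell(x,t_0)=A\rho(x)^{-2}$. On $B_0(x,\rho(x)/2)$ we have $\ell\le4K_0$ up to time $t_0$, and $\ell(\cdot,0)\le1\le K_0/A$. Also $t_0K_0\le c_na$, so $\rho(x)^2/t_0\ge A/(c_na)$.

Rescale $t_0$ to $1$, and put $K=t_0K_0$. If $A$ is large in terms of $n$ and $a$, then Lemma \ref{l-balls} shows that the hypotheses of Lemma \ref{l-step} hold. But $\ell(x,1)=K$, a contradiction. Hence $\rho^2\ell\le A(n,a)$.
\end{proof}

\subsection{Non-collapsing and curvature decay}

In the next two results, the constants $\kappa$ and $a_0$ do not depend on $a$. This is what allows the flow to be extended.

\begin{lma}\label{l-kappa}
There are $\kappa=\kappa(n,\Lambda)>0$ and $D=D(n,a)$ with the following property. Let $g(t)$, $t\in[0,1]$, be $a$-controlled with $\ell\le1$ on $B_1(x,D)\Subset W$. Suppose that $g_0$ satisfies {\rm(H2)} with $r=1$ on this ball. If $\rho\le\frac12$ and $|\Rm|\le\rho^{-2}$ on $B_1(x,\rho)\times[1-\rho^2,1]$, then
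$$\Vol_1(B_1(x,\rho))\ge\kappa\rho^{2n}.$$
\end{lma}

\begin{proof}
In this proof we use the Riemannian normalization $\p_tg=-2\Ric$, with the Riemannian Laplacian and scalar curvature. This changes constants only by dimensional factors. Put $\tau=1-t$. Let $q(y,\tau)$ be Perelman's reduced distance from $(x,1)$, defined by minimizing
$$\mathcal L(\gamma)=\int\sqrt\tau\,\big(\tR+|\gamma'|^2\big)\,d\tau$$
over curves in $B_1(x,D-1)$ and dividing by $2\sqrt\tau$.

On this ball $\tR\ge-C_n$, and $g(t)\ge c\,g(1)$ with $c=c(n,a)$ by Lemma \ref{l-chart}(c). Hence $q\ge-C_n$. By the Cauchy-Schwarz inequality, a curve that leaves $B_1(x,D/2)$ has $\mathcal L\ge cD^2/8-C_n$. So for $D$ large, all curves with $\mathcal L\le2(n+2)$ stay in a compact subset of the ball. It follows that minimizers exist on $\{q<n+2\}$ and that the variational arguments of \cite[\S7.1]{Pe} apply to them. They give $\min q(\cdot,\tau)\le n$ for $\tau\le1$, the monotonicity of the reduced volume element along minimizers, and the distributional inequality
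$$2\Delta q-|\nabla q|^2+\tR+(q-2n)/\tau\le0\qquad\text{on }\{q<n+2\}.$$

Take $\tau=1$, so that the metric is $g_0$, and put $h=e^{-q/2}$. The last inequality reads $-4\Delta h+\tR h\le(2n-q)h$. Thus
$$h\le C_n,\qquad\sup h\ge e^{-n/2},\qquad-4\Delta h+\tR_+h\le C_n\ \text{ on }\{q<n+2\}.$$
For $k\ge k_0=e^{-(n+1)/2}$, let $w=(h-k)_+$ and $v(k)=\Vol_0\{h>k\}$. The function $w$ is Lipschitz with compact support. Testing the inequality with $w$, and using (H2) and H\"older's inequality, gives
$$\|w\|_{\frac{2n}{n-1}}^2\le C_n\Lambda\int w\le C_n\Lambda\,\|w\|_{\frac{2n}{n-1}}\,v(k)^{\frac{n+1}{2n}}.$$
Hence $(k'-k)v(k')\le\int w\le C_n\Lambda\,v(k)^{1+1/n}$ for $k'>k$. Stampacchia's iteration yields $\sup h\le k_0+C_n\Lambda\,v(k_0)^{1/n}$. Therefore $v(k_0)\ge c(n,\Lambda)$. So the minimizers ending in $\{q<n+1\}$ at $\tau=1$ carry reduced volume at least $c'(n,\Lambda)>0$.

The rest is Perelman's argument \cite[\S7.3]{Pe}; see also \cite[\S26]{KL}. Suppose that $\Vol_1(B_1(x,\rho))=(\e\rho)^{2n}$ with $\e$ small. By monotonicity, the same minimizers carry reduced volume at least $c'$ at $\tau=\e\rho^2$. Those whose initial vector $Z$ satisfies $|Z|\le\frac1{10}\e^{-1/2}$ are then still in $B_1(x,\rho)$, and they contribute at most $C_n\e^n$. The others contribute at most $C_n\int_{|Z|>\e^{-1/2}/10}e^{-|Z|^2}dZ$. Both terms tend to zero with $\e$, so $\e\ge\e(n,\Lambda)$.
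\end{proof}

\begin{prop}\label{p-improve}
There are $a_0=a_0(n,\Lambda)\ge4$ and $\lambda=\lambda(n,\Lambda,a)\ge1$ with the following property. Let $g(t)$, $t\in[0,t_0]$, be $a$-controlled on $B_0(x,\lambda\sqrt{t_0})\Subset W$. Suppose that $g_0$ satisfies $\HH(\Lambda,\lambda\sqrt{t_0})$ on this ball. Then
$$|\Rm|(x,t_0)\le a_0t_0^{-1},\qquad\inj_{g(t_0)}(x)\ge\sqrt{a_0^{-1}t_0}.$$
\end{prop}

\begin{proof}
Rescale so that $t_0=1$. Let $D\ge1$ be given. By Proposition \ref{p-OB} and Lemmas \ref{l-balls} and \ref{l-kappa}, the following holds once $\lambda$ is large in terms of $n,\Lambda,a,D$.

\smallskip
$(*)$ \emph{On $B_1(x,D)\times[\frac12,1]$ we have $\ell\le1/D$. At each point $(y,t)$ of this set, if $\rho\le\frac14$ and $|\Rm|\le\rho^{-2}$ on $B_t(y,\rho)\times[t-\rho^2,t]$, then $\Vol_t(B_t(y,\rho))\ge\kappa\rho^{2n}$.}
\smallskip

Suppose that no $a_0$ gives the curvature bound. Then for each $k\in\mathbb N$ there is $a_k$ such that, for arbitrarily large $\lambda$, some $a_k$-controlled flow satisfies the hypotheses and has $|\Rm|(x,1)>k$. We choose $D_k\ge k$ large in terms of $a_k$. We then choose $\lambda_k\ge k$ so that $(*)$ holds with $D=D_k$.

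For a point $(y,t)$ with $Q=|\Rm|(y,t)\ge k$, consider the set
$$B_t\big(y,\sqrt{k/Q}\big)\times\big[t-k/(4Q),\,t\big].$$
Start at $(x,1)$. Whenever this set contains a point with $|\Rm|>4Q$, move to that point. After $j$ moves, $Q>4^jk$. Summing geometric series, all times that occur are at least $\frac23$, and the radii add up to at most $2$. The metrics $g(t)$, $t\in[\frac23,1]$, are equivalent with a constant depending on $a_k$. So all these sets lie over $B_1(x,D_k)$ if $D_k$ is large. Since $|\Rm|\le2a_k$ there, the process stops at some point $(y_k,t_k)$ with curvature $Q_k>k$.

Rescale by $Q_k$ at $(y_k,t_k)$. By $(*)$, \cite{CGT} and \cite{Ha}, a subsequence converges smoothly, together with the complex structures, to a complete non-flat ancient flow. The limit has bounded curvature and $\OB\ge0$, and it is non-collapsed at all scales in the parabolic sense of $(*)$. By Theorem \ref{t-ancient}, it is $N\times\C^{n-j}$, where $N$ is a non-flat compact Hermitian symmetric space.

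Choose a non-constant holomorphic map $f:\CP^1\to N\times\{0\}$. The tangent bundle of $N\times\C^{n-j}$ is generated by holomorphic sections, so $H^1(\CP^1,f^*T^{1,0})=0$. Thus the linearized Cauchy-Riemann operator at $f$ is surjective. By the implicit function theorem \cite[Chapter 3]{MS}, for large $k$ there are spheres $f_k$ that are holomorphic for the $k$th complex structure and converge smoothly to $f$. They lie in $B_0(x,\lambda_k)$. Their first Chern numbers equal a fixed integer $d$, and their $g(t_k)$-areas are at most $C/Q_k$ before rescaling. The flow equation gives
$$\int f_k^*\omega(0)=\int f_k^*\omega(t_k)+2\pi d\,t_k\le C/Q_k+2\pi|d|.$$
By (H3), the left side is at least $\lambda_k^2/\Lambda$, which tends to infinity. This contradiction proves the curvature bound.

After increasing $\lambda$, we can apply this bound at all points of $B_1(x,1)\times[\frac12,1]$. Then $(*)$ and \cite{CGT} bound $\inj_{g(1)}(x)$ from below in terms of $n$ and $\Lambda$. Increase $a_0$ accordingly.
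\end{proof}

\section{Existence of the \KR flow}\label{s-exist}

\subsection{Flows on geodesic balls}

With Proposition \ref{p-improve} available, we can run the extension scheme of \cite{Ho1,ST2} in the \K form given in \cite{LT}.

\begin{prop}\label{p-ext}
There are $a=a(n,\Lambda)$ and $T=T(n,\Lambda,b)\in(0,1]$ with the following property. Suppose that $g_0$ satisfies $\HH(\Lambda)$ on $B_0(p,R+1)$, and that $g(t)$, $t\in[0,S]$, is a $b$-controlled flow on this ball, with $S>0$. Then there is an $a$-controlled flow on $B_0(p,R)\times[0,T]$ that agrees with $g(t)$ for $t\le\min\{S,T\}$.
\end{prop}

\begin{proof}
Put $t_0=\min\{S,T\}$ and $R_0=R+\frac12$. If $\lambda(n,\Lambda,b)\sqrt T\le\frac14$, then Proposition \ref{p-improve} shows that $g(t)$ is $a_0$-controlled on $B_0(p,R_0)$ up to time $t_0$.

Suppose that the flow has been extended to an $a$-controlled flow on $B_0(p,R_j)\times[0,t_j]$, with $t_j<T$ and $R_j\le R_0$. The constant $a\ge a_0$ is fixed below. Let $\lambda=\lambda(n,\Lambda,a)$, and assume $\lambda\sqrt T\le1$. By Proposition \ref{p-improve}, the flow is $a_0$-controlled on $B_0(p,R_j-(\lambda+1)\sqrt{t_j})$.

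By Shi's estimates and Lemma \ref{l-balls}, there are $c\in(0,1)$ and $C$, depending only on $n$ and $a_0$, such that $g(t_j)$ satisfies the hypotheses of Lemma \ref{l-local} with
$$\rho=c\sqrt{t_j},\qquad U=B_0\big(p,R_j-(\lambda+C)\sqrt{t_j}\big).$$
We can also arrange that $U_{4\rho}\supset B_0(p,R_{j+1})$, where $R_{j+1}=R_j-(\lambda+2C)\sqrt{t_j}$. So the flow continues on $B_0(p,R_{j+1})$ until $t_{j+1}=(1+\alpha c^2)t_j$. On the new time interval, $|\Rm|\le\alpha^{-1}\rho^{-2}$ and $\inj\ge\alpha\rho$. Hence the extended flow is $a$-controlled if we set
$$a=\max\{a_0,\,2\alpha^{-2}c^{-2}\}.$$
This number depends only on $n$ and $\Lambda$.

Repeat until $t_j\ge T$. The times grow geometrically, so the total loss of radius is at most $C(n,\Lambda)\sqrt T$. This is less than $\frac12$ when $T$ is small.
\end{proof}

We arrange these flows in a pyramid, as in \cite{MT}.

\begin{thm}\label{t-pyramid}
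Given $\Lambda_1\le\Lambda_2\le\cdots$, there are constants $a_k,L_k$ and a non-increasing sequence $T_k>0$ with the following property. Let $(M^n,g_0)$ be complete and satisfy $\HH(\Lambda_k)$ on $B_0(p,k)$ for every $k$. Then for each $m$ there is a flow on
$$\bigcup_{k=1}^mB_0(p,k+1)\times[0,T_k]$$
that satisfies \eqref{e-est} with constants $a_k,L_k$ on $B_0(p,k)\times[0,T_k]$, for each $k\le m$. If $\Lambda_k$ is independent of $k$, then so are $a_k$, $L_k$ and $T_k$.
\end{thm}

\begin{proof}
Let $a_k=a(n,\Lambda_{k+2})$ and $T_k\le T(n,\Lambda_{k+2},a_{k+1})$ be given by Proposition \ref{p-ext}, with $T_k$ non-increasing. Apply Lemma \ref{l-local} to $g_0$ with a very small $\rho$. This gives a flow on $B_0(p,m+2)$ that is $a_{m+1}$-controlled for some short time. Now apply Proposition \ref{p-ext} successively with $R=m+1,m,\dots,2$. The resulting flow is $a_k$-controlled on $B_0(p,k+1)\times[0,T_k]$.

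Proposition \ref{p-OB}, applied on balls of radius $\frac14\Lambda_{k+2}^{-1/2}$, gives $\ell\le L_k$ on $B_0(p,k+\frac12)\times[0,T_k]$. Decrease $T_k$ so that, by Lemma \ref{l-balls}, $B_t(y,\sqrt t)\Subset B_0(p,k+\frac12)$ for $y\in B_0(p,k)$ and $t\le T_k$. The injectivity radius bound then holds at $y$. Lemma \ref{l-chart}(c), with time $t$ rescaled to $1$, gives $g(t)\le L_kg(s)$ at $y$ for $s\le t$, after increasing $L_k$.
\end{proof}

\subsection{Flows on $M\times[0,T]$}

\begin{proof}[Proof of Theorem \ref{t-flow}{\bf(I)}]
Theorem \ref{t-pyramid} gives flows on $B_0(p,m)\times[0,T]$ that satisfy \eqref{e-est} with constants independent of $m$. They have the same smooth initial metric and satisfy $|\Rm|\le a/t$. By \cite[Corollary 3.2]{Ch} and the version of Shi's estimates that includes the initial time, their curvatures and all derivatives are uniformly bounded on compact subsets of $M\times[0,T]$. This is the same step as in the proof of \cite[Theorem 3.1]{LT}. A subsequence converges smoothly to a flow on $M\times[0,T]$ satisfying \eqref{e-est}. It is complete by Lemma \ref{l-balls}.
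\end{proof}

\subsection{Necessity of the hypotheses}

\begin{proof}[Proof of Theorem \ref{t-flow}{\bf(II)}]
Assume $T\le1$. The constants $c,C$ below depend only on $n,\Lambda,a,T$. By Proposition \ref{p-OB}, $\ell\le C$ on $M\times[0,T]$.

For $x\in M$ and $s\le\sqrt T$, apply Lemma \ref{l-chart} with time $s^2$ rescaled to $1$, and scale back. We obtain a set $\Omega_{x,s}$, identified holomorphically with $\B(2r_0s)$, such that
\begin{equation}\label{e-Omega}
\begin{gathered}
g_0\ge c\,g_E\ \text{ on }\Omega_{x,s},\qquad\Vol_0(\Omega_{x,s})\le Cs^{2n},\\
B_0(x,cs)\subset\Omega_{x,s}\subset B_0(x,Cs).
\end{gathered}
\end{equation}
It follows that $cs^{2n}\le\Vol_0(B_0(x,s))\le Cs^{2n}$ for all small $s$.

By Lelong's inequality, a compact holomorphic curve through $x$ has Euclidean area at least $cT$ in $\Omega_{x,\sqrt T}$. With \eqref{e-Omega}, this proves (H3).

For a Borel set $E\subset\Omega_{x,s}$ with Lebesgue measure $|E|$, Lemma \ref{l-chart}(d) and \eqref{e-power} give
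$$\Vol_0(E)\le C\sigma^{-n\nu}|E|+C\sigma\log(2/\sigma)\,s^{2n}\qquad\text{for all }\sigma\in(0,1].$$
Hence for each $\e>0$ there is $\e'>0$, independent of $x$ and $s$, such that
\begin{equation}\label{e-Ainf}
\Vol_0(E)\ge\e s^{2n}\ \Longrightarrow\ |E|\ge\e's^{2n}.
\end{equation}

Now let $E\Subset M$ be open with smooth boundary and sufficiently small volume. For each $x\in E$ there is a small radius $s_x$ for which $E$ occupies exactly half the volume of $B_0(x,s_x)$. Let $\Omega=\Omega_{x,s_x/c}$, which contains this ball. By \eqref{e-Ainf}, both $\Omega\cap E$ and $\Omega\setminus E$ have Lebesgue measure at least $cs_x^{2n}$. The relative isoperimetric inequality in a Euclidean ball and \eqref{e-Omega} then give
$$\mathrm{Area}_0\big(\p E\cap B_0(x,Cs_x)\big)\ge cs_x^{2n-1}.$$
By Vitali's lemma, there are disjoint balls $B_0(x_j,Cs_{x_j})$ whose fivefold enlargements cover $E$. Thus
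$$\Vol_0(E)\le C\sum_js_{x_j}^{2n}\le C\Big(\sum_js_{x_j}^{2n-1}\Big)^{\frac{2n}{2n-1}}\le C\,\mathrm{Area}_0(\p E)^{\frac{2n}{2n-1}}.$$
This implies the Sobolev inequality for functions supported in balls of a fixed small radius. The volume bounds give a cover of $M$ by such balls with bounded overlap. A Lipschitz partition of unity then yields (H2) without the term $\tR_+$.
\end{proof}

\section{Applications}\label{s-app}

\subsection{Gromov-Hausdorff limits}

Gromov's compactness theorem for lower Ricci bounds is not available here. We obtain both the precompactness and the complex structure from the charts of Lemma \ref{l-Holder}.

\begin{proof}[Proof of Theorem \ref{t-GH}]
We may assume that $\Lambda_k$ is non-decreasing. Let $g_i(t)$ be the flow on $M_i$ given by Theorem \ref{t-pyramid} with $m=i$. Fix $k$, and let $i>k$. Apply Lemma \ref{l-Holder} after rescaling a fixed small time $t_k\le T_{k+1}$ to $1$. For each $x\in B_{g_i}(p_i,k)$ we get a holomorphic embedding $\Psi_{i,x}:\B\to M_i$ with $\Psi_{i,x}(0)=x$. It satisfies \eqref{e-Holder} for $d_{g_i}$, with constants $C_k,\theta_k$ independent of $i$ and $x$.

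{\sc Step 1: Precompactness.} Put $c=1/C_k$. By \eqref{e-Holder}, each ball $B_{g_i}(x,c)$ with $x\in B_{g_i}(p_i,k)$ is covered by at most $N(k,\e)$ balls of radius $\e$. Since $M_i$ is a length space, the balls of radius $c$ about a $\frac c4$-net of $B_{g_i}(p_i,s)$ cover $B_{g_i}(p_i,s+\frac c2)$. Induction on $s$ bounds the size of a $\frac c4$-net of $B_{g_i}(p_i,k)$, and then the size of an $\e$-net, independently of $i$. By Gromov's criterion, a subsequence converges to a proper length space $(M_\infty,d_\infty,p_\infty)$.

{\sc Step 2: The complex structure.} For each $k$, choose a countable dense subset of $B_{d_\infty}(p_\infty,k)$. For each of its points $x$, choose $x_i\in M_i$ converging to $x$. By the Arzel\`a-Ascoli theorem and a diagonal argument, the maps $\Psi_{i,x_i}$ converge to maps $\Psi_x:\B\to M_\infty$ that satisfy the distance bounds in \eqref{e-Holder}. The inclusion in \eqref{e-Holder} also passes to the limit, after doubling $C_k$. So each $\Psi_x$ is a bi-H\"older homeomorphism onto an open set, and these sets cover $M_\infty$.

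On compact subsets of its domain, a transition map $\Psi_y^{-1}\circ\Psi_x$ is the uniform limit of the holomorphic maps $\Psi_{i,y_i}^{-1}\circ\Psi_{i,x_i}$. It is therefore holomorphic, and the convergence is smooth. Thus the maps $\Psi_x$ form a holomorphic atlas.

{\sc Step 3: The limit flow.} By Lemma \ref{l-chart}(a), the flow equation and Shi's estimates, the metrics $\Psi_{i,x_i}^*g_i(t)$ are uniformly equivalent to $g_E$ and bounded in $C^\infty$ on compact subintervals of $(0,T_{k+1}]$. After passing to a further subsequence, they converge smoothly. The limits agree on overlaps by Step 2. They define a \KR flow $g_\infty(t)$, which inherits \eqref{e-est}. Shifting the index $k$ gives {\bf(I)}.

For {\bf(II)}, use the complete flows of Theorem \ref{t-flow}{\bf(I)} instead. The charts then have uniform size on all of $M_i$, and Step 3 gives pointed smooth convergence for each $t\in(0,T]$. By \eqref{e-est} and Lemma \ref{l-balls},
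$$L^{-1/2}d_{g_i(t)}\le d_{g_i}\le d_{g_i(t)}+\beta\sqrt{at}.$$
These inequalities pass to the limit. The second shows that $g_\infty(t)$ is complete.
\end{proof}

\begin{rem}\label{r-LT}
Assume \eqref{e-LT}. Volume comparison and the local Sobolev inequality for lower Ricci bounds \cite{SC} give (H2) on $B_{g_i}(p_i,k)$, with a constant depending only on $n,v,k$. For (H3), use the flow of \cite[Theorem 1.2]{LT}. On a slightly larger ball it exists until a uniform time $S$, with a uniform Ricci lower bound. So $g_i(S)\le Cg_i$, and $g_i(S)$ has bounded geometry. Lelong's inequality in a chart for $g_i(S)$ then bounds the area of compact holomorphic curves from below. Hence Theorem \ref{t-GH} applies.
\end{rem}

\subsection{\K manifolds with non-negative curvature}

Chau and Tam \cite{CT2} used exhaustions by holomorphic balls to embed \K manifolds in $\C^n$. We construct such an exhaustion with two-sided bounds on the transition maps, which is what Theorem \ref{t-basin} requires.

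\begin{proof}[Proof of Corollary \ref{c-unif}]
We may assume $\Lambda\ge1$. For every $r>0$, the metric $r^{-2}g_0$ satisfies $\HH(\Lambda)$ on $M$. Fix $p\in M$. By Theorem \ref{t-flow}{\bf(I)} and Lemma \ref{l-Holder}, there are holomorphic embeddings $\Psi_r:\B\to M$ with
$$C^{-1}r|z|\le d_0(p,\Psi_r(z))\le Cr|z|^\theta,\qquad B_0(p,r/C)\subset\Psi_r(\B),$$
where $C\ge1$ and $\theta$ do not depend on $r$.

Put $r_j=(2C^2)^j$. The sets $\Psi_{r_j}(\B)$ increase and exhaust $M$. The maps $F_j=\Psi_{r_{j+1}}^{-1}\circ\Psi_{r_j}$ are injective, fix $0$, and satisfy $|F_j|\le\frac12$ on $\B$. By the classical Schwarz lemma, $|F_j(z)|\le|z|/2$.

Choose $\delta\in(0,\frac12)$ with $2C^4\delta^\theta<1$. Then $\Psi_{r_{j+1}}(\B(\delta))\subset B_0(p,r_j/C)$, so $F_j(\B)\supset\B(\delta)$. The Schwarz lemma for $F_j^{-1}:\B(\delta)\to\B$ gives $|F_j(z)|\ge\delta|z|$ when $F_j(z)\in\B(\delta)$. For other $z$ this inequality is obvious. Since $M$ is the direct limit of the maps $F_j$, Theorem \ref{t-basin} shows that $M$ is biholomorphic to $\C^n$.

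Finally, suppose that $\OB\ge0$, $\Ric\ge0$ and the volume growth is maximal. Then the Euclidean Sobolev inequality holds \cite{SC}, and it implies \eqref{e-Sob}. There are no rational curves, because $M$ is biholomorphic to a domain in $\C^n$ by \cite[Corollary 1.1]{LT}.
\end{proof}

\appendix

\section{Auxiliary results}\label{s-aux}

The first result is the shrinking balls lemma of Simon and Topping \cite[Corollary 3.3]{ST1}.

\begin{lma}\label{l-balls}
There is $\beta=\beta(n)\ge1$ such that if a flow satisfies $|\Rm|\le a/t$ on $B_0(x,r)\Subset W$ for $t\in(0,T]$, then $B_t(x,r-\beta\sqrt{at})\subset B_0(x,r)$ for $t\in[0,T]$.
\end{lma}

The next one combines \cite[Lemmas A.1 and A.2]{LT} with the injectivity radius estimate of \cite{CGT}.

\begin{lma}\label{l-local}
There is $\alpha=\alpha(n)\in(0,1)$ with the following property. Let $(N^n,h)$ be a \K manifold and let $U\Subset N$ be open. Suppose that at each $x\in U$,
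$$B_h(x,\rho)\Subset N,\quad|\Rm|\le\rho^{-2},\quad|\nabla\Rm|\le\rho^{-3},\quad\inj_h(x)\ge\rho.$$
Put $U_s=\{x:B_h(x,s)\Subset U\}$. Then there is a \KR flow starting from $h$ on $U_\rho\times[0,\alpha\rho^2]$, and on $U_{4\rho}$ it satisfies $|\Rm|\le\alpha^{-1}\rho^{-2}$ and $\inj\ge\alpha\rho$.
\end{lma}

\begin{thm}[Li-Ni \cite{LN}, Y. Li \cite{Li}]\label{t-ancient}
Let $(M^n,g(t))$ be a complete ancient \KR flow with bounded curvature and $\OB\ge0$. Suppose that there is $\kappa>0$ such that $\Vol_t(B_t(x,\rho))\ge\kappa\rho^{2n}$ whenever $|\Rm|\le\rho^{-2}$ on $B_t(x,\rho)\times[t-\rho^2,t]$. Then $M$ is holomorphically isometric to $N^j\times\C^{n-j}$, where $N$ is a compact Hermitian symmetric space.
\end{thm}

Indeed, the bisectional curvature is non-negative by \cite[Theorem 1.3(i)]{LN}. So $|\Rm|\le C_n\tR$, and $\tR$ is non-decreasing in time by Cao's Harnack inequality \cite{Cao}. Hence the volume bound holds, with a smaller $\kappa$, whenever $\tR\le\rho^{-2}$ on $B_t(x,\rho)$ at the single time $t$. This is the hypothesis of \cite[Theorem 1.1]{Li}.

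\begin{thm}[Forn{\ae}ss-Stens{\o}nes \cite{FS}, Bera-Verma \cite{BV}]\label{t-basin}
Let $F_j:\B\to\B$ be injective holomorphic maps with $A|z|\le|F_j(z)|\le B|z|$, where $0<A<B<1$ do not depend on $j$. Then the direct limit of $\B\xrightarrow{F_0}\B\xrightarrow{F_1}\cdots$ is biholomorphic to $\C^n$.
\end{thm}

The direct limit is called the abstract basin. By \cite{FS}, it is biholomorphic to the basin of attraction of a sequence of automorphisms of $\C^n$ that satisfy bounds of the same kind on a fixed ball about $0$. By the main theorem of \cite{BV}, every such basin is biholomorphic to $\C^n$.

\section{Two examples}\label{s-examples}

\subsection{A limit of odd dimension}

Take a closed Riemann surface of genus at least $n+1$ with holomorphic sectional curvature $-1$. Let $\Sigma$ be a connected Galois cover with deck group $\mathbb Z^{2n+1}$. Let $(M,g)=\Sigma\times\CP^{n-1}$, where the second factor has holomorphic sectional curvature $1$. If $X=(x,X')$ and $Y=(y,Y')$ are orthogonal, then $|\langle X',Y'\rangle|=|x||y|$. Hence
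$$R(X,\bar X,Y,\bar Y)=-|x|^2|y|^2+\tfrac12\big(|X'|^2|Y'|^2+|\langle X',Y'\rangle|^2\big)\ge0.$$

The manifold $M$ covers a compact manifold with deck group $\mathbb Z^{2n+1}$. By \cite{CS}, it satisfies the isoperimetric inequality $\Vol(E)^{(2n-1)/2n}\le C\,\mathrm{Area}(\p E)$. So the metrics $g_i=i^{-2}g$ have $\OB\ge0$ and satisfy the Euclidean Sobolev inequality with a fixed constant. They also satisfy $\Vol\,B_{g_i}(x,r)\ge vr^{2n}$ for all $x$ and $r$, with $v$ fixed. However, $(M,g_i)$ converges to $\mathbb R^{2n+1}$ with a norm \cite{Bu}, which is not a complex manifold.

Thus the Ricci bound cannot be deleted from \eqref{e-LT}. Likewise, the condition on rational curves cannot be deleted from Theorem \ref{t-GH} or Corollary \ref{c-unif}.

\begin{rem}
The arXiv version of \cite[Theorem 1.4]{LN} states a uniform existence time for metrics of bounded curvature, with $n\ne3$, under only a lower bound on $\OB$ and on the volume of unit balls. The flows from the metrics $g_i$ become singular at times of order $i^{-2}$, so a further hypothesis is needed there. We have not used that statement.
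\end{rem}

\subsection{No lower bound on the Ricci curvature}

We use $U(n)$-invariant metrics; see \cite{WZ,NZ} for related examples. Choose a smooth non-increasing function $\gamma(\sigma)$ that equals $1$ for $\sigma\le0$, equals $\frac12$ for large $\sigma$, and satisfies $\gamma''\le2(1-\gamma)$. For instance, take $\gamma$ concave while $\gamma\ge\frac34$, with $\gamma''\le\frac12$ afterwards.

Put $s=\log|z|^2$. Let $\sigma(s)$ solve $d\sigma/ds=\gamma(\sigma)$ with $\sigma(0)=0$, and put $\tau=e^\sigma$. Define $\omega=\ddb P(s)$ on $\C^n$, where $P'=\tau$. This metric is Euclidean near $0$. The map $z\mapsto\sqrt\tau\,z/|z|$ is bi-Lipschitz from $(\C^n,\omega)$ onto Euclidean space. So $\omega$ is complete and satisfies the Euclidean Sobolev inequality.

Take a unitary frame with $e_1$ radial, and let $j,k\ge2$ be distinct. Up to symmetries, the non-zero curvature components are
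\begin{gather*}
A=R_{1\bar11\bar1}=-\frac{\gamma'+\gamma''}{\tau},\qquad B=R_{1\bar1j\bar j}=-\frac{\gamma'}{\tau},\\
C=R_{j\bar jj\bar j}=2R_{j\bar jk\bar k}=\frac{2(1-\gamma)}{\tau}.
\end{gather*}
Thus $B$, $C$ and $A+C$ are non-negative. For orthogonal $X=xe_1+X'$ and $Y=ye_1+Y'$ we have $|X'||Y'|\ge|xy|$, and so
\begin{align*}
R(X,\bar X,Y,\bar Y)&=A|xy|^2+B\big(|x|^2|Y'|^2+|y|^2|X'|^2-2|xy|^2\big)\\
&\qquad+\tfrac12C\big(|X'|^2|Y'|^2+|xy|^2\big)\\
&\ge(A+C)|xy|^2\ge0.
\end{align*}
On the other hand,
$$R_{1\bar1}=A+(n-1)B=-\tau^{-1}e^{-n\sigma}(e^{n\sigma}\gamma')'.$$
This is negative somewhere, because $e^{n\sigma}\gamma'$ takes negative values and later vanishes. Therefore the metrics $i^{-2}\omega$ satisfy $\HH(\Lambda)$ with a fixed $\Lambda$, while the infimum of their Ricci curvature on the unit ball about $0$ tends to $-\infty$.

\end{document}
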